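\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Mat}{{\mathbb M}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\vp}{\varphi}
\newcommand{\si}{\sigma}
\newcommand{\al}{\alpha}
\newcommand{\tl}{\widetilde\ell}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\op}{{\rm op}}
\newcommand{\lla}{\langle\!\langle}
\newcommand{\rra}{\rangle\!\rangle}
\newcommand{\step}[2]{\medskip\noindent\fbox{Step #1}\ \emph{#2}\ }

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\begin{center}
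{\large\textbf{Superrigidity of the $q$-Brownian Motion}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

{\small\noindent{\bf Abstract:}
Deya, Noreddine and Nourdin \cite{DNN} found that multiple integrals of order $k$ with respect to a $q$-Brownian motion can approximate a $q^{k^2}$-Brownian motion. We determine which such processes can be realized exactly. Let $M_q$ be the von Neumann algebra of a $q$-Brownian motion, $-1<q<1$. We prove that, for $r\neq0$, every $r$-Brownian motion in $M_q$ is unitarily conjugate to a process in the first chaos, so that $r=q$. More generally, we classify all embeddings of $M_r$ into amplifications of $M_q$. Thus, for $q\ne0$, no factor $M_q$ embeds into another one, the fundamental group of $M_q$ is trivial, and its outer automorphism group is the orthogonal group of $L^2(\R_+)$. This strengthens the non-isomorphism theorems of Caspers and of Ding and Yang. We also obtain a converse to the $q$-Breuer--Major theorem.}

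\section{Introduction and main results}

The probability space of a classical Brownian motion $B$ carries many other Brownian motions which are not linear functionals of $B$. One may take $\int_0^t{\rm sign}(B_s)\,dB_s$, or expand $B$ in an orthonormal basis and apply a measure-preserving map to each Gaussian coefficient. The second recipe works equally well for the free Brownian motion. We shall show that nothing of the kind is possible for the $q$-Brownian motions that lie between these two processes.

Let us first fix the vocabulary. A \emph{$W^*$-probability space} is a von Neumann algebra with a faithful normal tracial state $\vp$, and $\|x\|_2=\vp(x^*x)^{1/2}$. A \emph{process} is a family of self-adjoint elements, and \emph{convergence in law} means convergence of all joint moments. For a pairing $\varpi$ of $\{1,\dots,n\}$, we let ${\rm Cr}(\varpi)$ be the number of quadruples $a<b<c<d$ with $\{a,c\},\{b,d\}\in\varpi$.

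\begin{definition}
Let $q\in(-1,1)$. A process $\{X_t\}_{t\ge0}$ is a $q$-Brownian motion if its joint moments are
\[
\vp(X_{t_1}\cdots X_{t_n})=\sum_{\varpi}q^{{\rm Cr}(\varpi)}\prod_{\{a,b\}\in\varpi}(t_a\wedge t_b),
\]
where $\varpi$ runs over the pairings of $\{1,\dots,n\}$ and $0^0=1$.
\end{definition}

Such processes were constructed by Bo\.zejko and Speicher \cite{BS91}. The value $q=0$ gives the free Brownian motion, and $q\to1$ gives the classical one. We write $M_q$ for the von Neumann algebra generated by $X$; it is a II$_1$ factor \cite{BKS}. The space $L^2(M_q)$ is the orthogonal sum of the \emph{chaoses} $\{I_k(f)\}$, where $I_k$ is the multiple integral of Donati-Martin \cite{DM}. We denote by $P_k$ the projection onto the $k$th chaos. Every linear isometry $V$ of the real space $L^2(\R_+)$ gives a new $q$-Brownian motion $I_1(V{\bf 1}_{[0,t]})$, hence an embedding $\Gamma(V):M_q\to M_q$.

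Our starting point is that the higher chaoses produce, in the limit, Brownian motions with other parameters.

\begin{theorem}[Deya, Noreddine, Nourdin \cite{DNN}]\label{t:dnn}
Let $q\in[0,1)$ and $k\ge1$. Integrals $I_k(f_n)$ with symmetric kernels and unit variance converge in law to a standard $q^{k^2}$-Gaussian variable if and only if their fourth moments tend to $2+q^{k^2}$. Moreover, the normalized partial sums of the $k$th $q$-Hermite polynomial of the increments $X_{l+1}-X_l$ converge in law to a $q^{k^2}$-Brownian motion.
\end{theorem}

The second assertion is a case of their $q$-Breuer--Major theorem. One is led to ask which $r$-Brownian motions actually live in $M_q$. If the new process is required to generate $M_q$, its existence is the isomorphism problem for these algebras. Building on \cite{BCKW}, Caspers \cite{Ca} distinguished $q\neq0$ from $q=0$, and the problem was recently settled in full.

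\begin{theorem}[Ding, Yang \cite{DY}]\label{t:dy}
The factors $M_q$, $q\in(-1,1)$, are pairwise non-isomorphic.
\end{theorem}

Our main result removes the requirement that the process be generating, and it identifies the process as well as its parameter.

\begin{theorem}\label{t:process}
Let $q,r\in(-1,1)$ with $r\ne0$, and let $\{Y_t\}_{t\geq0}$ be an $r$-Brownian motion in $M_q$. Then $r=q$, and there are a unitary $u\in M_q$ and a linear isometry $V$ of $L^2(\R_+)$ such that
\[
Y_t=u\,I_1(V{\bf 1}_{[0,t]})\,u^*,\qquad t\ge0.
\]
The isometry is unique, and $u$ is unique up to a scalar. If $Y$ is adapted to the filtration of $X$, then $u$ is a scalar.
\end{theorem}

For $q\neq0$, the algebra $M_q$ therefore determines its chaos decomposition up to an inner automorphism.

The result extends to matrices over $M_q$. For $t>0$, the \emph{amplification} $M_q^t$ is the factor $p\,\Mat_d(M_q)\,p$, where $p$ is a projection with $({\rm Tr}\otimes\vp)(p)=t$. By an embedding we mean a unital normal $*$-homomorphism.

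\begin{theorem}[Superrigidity]\label{t:embed}
Let $q,r\in(-1,1)$ with $r\ne0$, and let $t>0$. Then $M_r$ embeds into $M_q^t$ if and only if $r=q$ and $t$ is an integer. In that case, every embedding is unitarily conjugate to
\[
x\mapsto\diag\big(\Gamma(V_1)x,\dots,\Gamma(V_t)x\big)
\]
for some isometries $V_1,\dots,V_t$, which are unique up to order. In particular, for $q\ne0$:

\smallskip\noindent
(i) ${\rm Aut}(M_q)={\rm Inn}(M_q)\rtimes O(L^2(\R_+))$;

\smallskip\noindent
(ii) the fundamental group $\{t>0:M_q^t\cong M_q\}$ is trivial;

\smallskip\noindent
(iii) every subfactor of $M_q$ of finite Jones index has integer index.
\end{theorem}

Factors whose embeddings can all be described were built by Popa and Vaes \cite{PV} from carefully chosen group actions. Theorem \ref{t:embed} shows that the same phenomenon occurs for the algebras of Bo\.zejko and Speicher. Having infinitely many variables is essential: with a fixed finite number of them, Guionnet and Shlyakhtenko \cite{GS} proved that the algebra does not depend on $q$ when $|q|$ is small. We do not treat the case $r=0$, nor the type III versions of these algebras, whose rigidity is the subject of \cite{Is}.

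As a last application, we show that the limits in Theorem \ref{t:dnn} are the only possible ones, even if all chaoses are used at once.

\begin{theorem}[Converse to the $q$-Breuer--Major theorem]\label{t:limit}
Let $q,r\in(-1,1)$ with $r\ne0$. Let $\{Y^n_t\}_{t\ge0}$ be processes in $M_q$ that converge in law to an $r$-Brownian motion, and assume that
\begin{equation}\label{tight}
\lim_{m\to\infty}\sup_n\sum_{k>m}\|P_kY_t^n\|_2^2=0\qquad\text{for every }t\geq 0.
\end{equation}
Then $r=q^{k^2}$ for some $k\ge1$, and there are unitaries $u_n\in M_q$ such that
\[
\|(1-P_k)(u_n^*Y_t^nu_n)\|_2\to0\qquad\text{for every }t\ge0.
\]
\end{theorem}

Condition (\ref{tight}) cannot be dropped, because every $r$-Brownian motion is a limit in law of matrix processes \cite{Sn}.

Let us describe the proof. We take normalized sums of remote coordinates of the given process. Their limits have the form $\sum aZb$, where $a,b\in M_q$ and the $Z$'s are new Gaussian variables with parameters $q^{k^2}$, as in Theorem \ref{t:dnn}. Let $k$ be the lowest order that occurs. The main idea is to \emph{divide the weight of each crossing between new variables by $q^{k^2}$}. This preserves positivity, and it makes the new variables of order $k$ commute. Their moments then grow factorially, which forces $r=q^{k^2}$. This identity says that a fourth moment is extremal, and the case of equality yields the unitary $u$.

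Section \ref{s:2} introduces the chaoses that arise as limits and proves two lemmas on words containing new variables. Section \ref{s:3} contains a general rigidity theorem, from which Theorems \ref{t:process}, \ref{t:embed} and \ref{t:limit} follow.

\section{Graded $q$-Gaussian chaos and Wick formulae}\label{s:2}

In this section $q\in(-1,1)$ is fixed and $C_q=\prod_{i\ge1}(1-|q|^i)^{-1}$. Inner products are linear in the first variable.

\subsection{Graded chaos}

A \emph{graded space} is a real Hilbert space $H=\bigoplus_{k\ge1}H_k$. A vector $h\in H_k$ is a \emph{letter} of \emph{weight} $|h|=k$. A \emph{word} $h_1\cdots h_n$ is a tensor product of letters, and its weight is the sum of their weights. The Fock space $\cF=\cF(H)$ is the completion of the complex tensor algebra of $H$ for the inner product
\begin{equation}\label{inner}
\langle h_1\cdots h_n,g_1\cdots g_m\rangle=\delta_{n,m}\sum_{\si\in\mathfrak S_n}\ \prod_{i<j,\ \si(i)>\si(j)}q^{|h_i||h_j|}\ \prod_i\langle h_i,g_{\si(i)}\rangle .
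\end{equation}
We write $\Omega$ for the empty word, $\cF_a$ for the subspace of weight $a$, and $\cB_a$ for an orthonormal basis of $\cF_a$. The operator $T_s$ acts on $\cF_a$ as multiplication by $s^a$. Concatenation is denoted by a dot, and $\ell(\xi)\zeta=\xi\cdot\zeta$, $\tl(\xi)\zeta=\zeta\cdot\xi$. The antilinear involution $\xi\mapsto\xi^*$ reverses words.

This is a case of the construction in \cite{BS94}, from which we recall the following facts. On each $\cF_a$, the norm (\ref{inner}) is equivalent to the usual tensor norm. For letters $g,h$,
\begin{equation}\label{ccr}
\ell(h)^*\ell(g)=\langle g,h\rangle+q^{|g||h|}\ell(g)\ell(h)^*,\qquad
[\ell(h)^*,\tl(g)]=\langle g,h\rangle\,T_{q^{|h|}}.
\end{equation}
The first relation and $\ell(h)^*\Omega=0$ determine (\ref{inner}). The operators $X(h)=\ell(h)+\ell(h)^*$ generate a von Neumann algebra $M=\Gamma_q(H)$, on which $\vp(x)=\langle x\Omega,\Omega\rangle$ is a faithful trace. We identify $x$ with $x\Omega$, so that $L^2(M)=\cF$. When $H=H_1=L^2(\R_+)$, we have $M=M_q$ and $\cF_k$ is the $k$th chaos.

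An isometry $H\to\widetilde H$ that preserves weights induces a trace-preserving embedding. The conditional expectation $E:\Gamma_q(\widetilde H)\to M$ kills every word that contains a letter orthogonal to $H$. If $z,z'$ are letters of weight $k$ orthogonal to $H$, then (\ref{ccr}) gives
\begin{equation}\label{sandwich}
E\big(X(z)\,x\,X(z')\big)=\langle z,z'\rangle\,T_{q^k}x,\qquad x\in M.
\end{equation}
For $|s|\le1$, the map $T_s$ is unital, trace-preserving and completely positive on $M$. Indeed, it is the embedding induced by $h\mapsto s^{|h|}h\oplus(1-s^{2|h|})^{1/2}h$, followed by $E$.

Let $W(\xi)$ denote the element of $M$ with $W(\xi)\Omega=\xi$. The next lemma is standard, see \cite{BKS,Bo,Kr,Nou}; we recall the argument to account for the weights.

\begin{lemma}\label{l:wick}
Concatenation $\mu:\cF_a\otimes\cF_b\to\cF_{a+b}$ is injective, with $\|\mu\|^2\le C_q$. For $\xi\in\cF_a$ and $\xi'\in\cF_b$,
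\begin{align}
W(\xi)&=\sum_{c=0}^a\sum_{\al\in\cB_c}\ell\big(\tl(\al)^*\xi\big)\,\ell(\al^*)^*,\label{wick}\\
\ell(\xi)^*\ell(\xi')&=\sum_{c=0}^{a\wedge b}q^{(a-c)(b-c)}\sum_{\al\in\cB_c}\ell\big(\ell(\al)^*\xi'\big)\,\ell\big(\ell(\al)^*\xi\big)^*.\label{order}
\end{align}
\end{lemma}

\begin{proof}
For the usual tensor norms $\mu$ is isometric, so it is injective. By (\ref{inner}), its adjoint $\Delta_{a,b}$ sums over all splittings of a word into two subwords of weights $a$ and $b$, with a factor $q^{|g||h|}$ whenever a letter $g$ of the second subword precedes a letter $h$ of the first. Let a letter of weight $k$ occupy $k$ consecutive sites. Then $\Delta_{a,b}\mu$ is a sum, over the $(a,b)$-shuffles $\si$ of the sites, of $q^{{\rm inv}(\si)}$ times a partial isometry for the usual norm. Its spectral radius $\|\mu\|^2$ is thus at most $\sum_\si|q|^{{\rm inv}(\si)}\le C_q$.

Formula (\ref{wick}) follows by induction from (\ref{ccr}) and $W(h\cdot\xi)=X(h)W(\xi)-W(\ell(h)^*\xi)$. For (\ref{order}), sort the permutations in $\langle\xi'\cdot\zeta',\xi\cdot\zeta\rangle$ according to the letters of $\xi'$ that are matched with letters of $\xi$. If their total weight is $c$, the remaining letters of $\xi$ and $\xi'$ cross each other and contribute $q^{(a-c)(b-c)}$.
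\end{proof}

We regard $\Delta_{a,b}\xi\in\cF_a\otimes\cF_b$ as a Hilbert--Schmidt matrix, with operator norm $\|\Delta_{a,b}\xi\|_\infty$. The row $(\ell(\al))_{\al\in\cB_a}$ has norm at most $C_q^{1/2}$, so
\begin{equation}\label{row}
\Big\|\sum_{\al\in\cB_a,\,\beta\in\cB_b}c_{\al\beta}\,\ell(\al)\ell(\beta)^*\Big\|\le C_q\|(c_{\al\beta})\|_\infty .
\end{equation}
Together with (\ref{wick}), this gives Bo\.zejko's inequality
\begin{equation}\label{haag}
\|W(\xi)\|\le C_q^{3/2}(a+1)\|\xi\|,\qquad\xi\in\cF_a.
\end{equation}

\subsection{Limits of chaoses}

Fix a free ultrafilter $\omega$ on $\N$. Let $M^\omega$ be the tracial ultrapower of $M$ and $\cF^\omega$ the Hilbert space ultrapower of $\cF$. By (\ref{haag}), the space
\[
\widehat\cF=\bigoplus_{a\ge0}(\cF_a)^\omega\subset\cF^\omega
\]
is contained in $L^2(M^\omega)$. Let $\widehat H_k$ be the set of all $z=(z_i)=z^*$ in $(\cF_k)^\omega$ such that
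\begin{equation}\label{contr}
\lim_{i\to\omega}\|\Delta_{a,k-a}z_i\|_\infty=0\qquad\text{for }1\le a<k.
\end{equation}
This plays the role of the condition on contractions in \cite{DNN}. The next proposition says that such sequences generate all limits of bounded order. For classical polynomials, a description of this type is given in \cite{HMP}.

\begin{proposition}\label{p:limit}
Concatenation identifies $\widehat\cF$ with the Fock space of the graded space $\widehat H=\bigoplus_k\widehat H_k\supset H$. The elements $(W(z_i))_i$, for $z\in\widehat H_k$ and $k\geq1$, are the corresponding variables $X(z)$. They generate an algebra $\widehat M=\Gamma_q(\widehat H)$ with $M\subset\widehat M\subset M^\omega$ and $L^2(\widehat M)=\widehat\cF$.
\end{proposition}

\begin{proof}
Condition (\ref{contr}) says that $z$ is orthogonal to all concatenations of two vectors of $\widehat\cF$ of positive weight. It is invariant under the involution. By induction on the weight, the words in $\widehat H$ are therefore total in $\widehat\cF$.

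Let $z\in\widehat H_a$ and $z'\in\widehat H_b$. By (\ref{row}) and (\ref{contr}), all terms of (\ref{order}) tend to zero in norm, except those with $c=0$ or $c=a=b$. Hence $\ell(z)$ and $\ell(z')$ satisfy the first relation in (\ref{ccr}). In the same way, only the terms $c=0$ and $c=a$ of (\ref{wick}) survive, so $(W(z_i))_i$ acts as $\ell(z)+\ell(z)^*$.
\end{proof}

We also need to control sequences whose weight tends to infinity. The following estimate is of Akemann--Ostrand type and is essentially known, see \cite{Sh,DP,DY}. We include a direct proof. Matrices carry the trace $\tau={\rm Tr}\otimes\vp$.

\begin{lemma}\label{l:ao}
If the entries of $y\in\Mat_d(M^\omega)$ are orthogonal to $\widehat\cF$, and $a_j,b_j\in\Mat_d(M)$, then
\[
\Big\|\sum_{j=1}^Na_jyb_j\Big\|_2\le\Big\|\sum_{j=1}^Na_j\otimes b_j^\op\Big\|_{\min}\|y\|_2.
\]
Moreover, $\|\sum_{j=1}^NX(h_j)\otimes X(h_j)^\op\|_{\min}\le4C_q^3\sqrt N$ for orthonormal letters $h_j$ of weight one.
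\end{lemma}

\begin{proof}
Let $S$ be a finite sum of tensors $W(\xi)\otimes W(\xi')^\op$ with $\xi\in\cF_a$, $\xi'\in\cF_b$. Let it act on $\cF^\omega\ominus\widehat\cF$ by left and right multiplication. On this space $T_s=0$ for $|s|<1$, so by (\ref{ccr}) the left creation operators commute with the right ones and with their adjoints. Apply (\ref{wick}) and its right-hand version. This writes $S$ as a sum of $(a+1)(b+1)$ products of a row $(\ell(\al)\tl(\beta))_{\al,\beta}$, a scalar matrix, and the adjoint of such a row. The rows have norm at most $C_q$, and the matrix has Hilbert--Schmidt norm at most $C_q\|S\|_2$. So $S$ acts with norm at most $C_q^3(a+1)(b+1)\|S\|_2$. The same proof applies on $\cF\otimes\cF$ and gives the last assertion.

Now let $S=\sum a_j\otimes b_j^\op$, where all entries have weight at most $n$. By the above, $S$ acts with norm at most $C_{q,d}(n+1)^4\|S\|_{\min}$. Apply this to $(S^*S)^m$, take $2m$th roots and let $m\to\infty$. This proves the inequality for entries of bounded weight, hence for their norm limits. By (\ref{haag}), the entries of $T_sa_j$ and $T_sb_j$ are such limits for arbitrary $a_j,b_j$ and $0<s<1$. Since $T_s\otimes T_s$ contracts the minimal norm, it remains to let $s\to1$. This is legitimate because $y$ is bounded and $T_sx\to x$ in $L^2$, with $\|T_sx\|\leq\|x\|$.
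\end{proof}

\subsection{Colored words}\label{ss:color}

Fix $k\ge1$ and a countable set $F$. In a graded space $\widetilde H\supset H$, consider orthonormal letters $e_f^j$ ($f\in F$, $j\ge1$) that are orthogonal to $H$. Assume that the weight of $e_f^j$ depends only on $f$ and is at least $k$. We call $e_f^j$ a \emph{mark} of \emph{color} $j$, and we set $Z_f^j=X(e_f^j)$.

\begin{definition}
Let $\si=(\si_1,\dots,\si_n)$ be a list of distinct colors. We let $\cF[\si]$ be the closed span of the words that consist of letters of $H$ and of exactly $n$ marks, whose colors are $\si_1,\dots,\si_n$ from left to right. We let $\cG[\si]$ be the closed span of those among these words in which the marks are consecutive and all have weight $k$.
\end{definition}

Both spaces reduce $\ell(h)$ and $\tl(h)$ for $h\in H$, so they are $M$-bimodules. Let $a_0,\dots,a_n$ be polynomials in the $X(h)$, $h\in H$. Expanding $a_0Z^{\si_1}_{f_1}a_1\cdots Z^{\si_n}_{f_n}a_n$ into words can only contract letters of $H$. By induction on the length, such products span a dense subspace of $\cF[\si]$. Approximating one factor at a time in $L^2$, we deduce that
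\begin{equation}\label{product}
y_1\cdots y_n\in\cF[\si]\quad\text{whenever }y_i\in\cF[\si_i]\cap\Gamma_q(\widetilde H)\text{ for all }i.
\end{equation}

Suppose that $q\ne0$. For $\si,\si'\in\mathfrak S_n$, let $D(\si,\si')$ be the number of pairs of colors that appear in opposite orders in the two lists. On the external direct sum $\bigoplus_{\si\in\mathfrak S_n}\cF[\si]$, define a Hermitian form by
\[
\lla\zeta,\zeta'\rra=q^{-k^2D(\si,\si')}\langle\zeta,\zeta'\rangle,\qquad\zeta\in\cF[\si],\ \zeta'\in\cF[\si'].
\]
We write $\zeta\sim\zeta'$ if $\lla\zeta-\zeta',\zeta-\zeta'\rra=0$. The next lemma is related to the positivity theorem of \cite{BS94} and to the description of null vectors in \cite{JPS}.

\begin{lemma}\label{l:pos}
(i) The form $\lla\cdot,\cdot\rra$ is positive semidefinite.

\noindent
(ii) If $\zeta'\in\cG[\si']$ is obtained from $\zeta\in\cG[\si]$ by reordering the marks in each word, then $\zeta\sim\zeta'$.

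\noindent
(iii) Let $n\ge2$, and let $\zeta_\si\in\cF[\si]$, $\si\in\mathfrak S_n$, satisfy $\zeta_\si\sim\zeta_{\si'}$ for all $\si,\si'$. Then $\zeta_\si\in\cG[\si]$ for all $\si$.
\end{lemma}

\begin{proof}
Choose an orthonormal basis of $H$ made of letters. Words with different multisets of letters are orthogonal for both forms, so we may fix the multiset. We may also assume that its letters are distinct. Indeed, if a letter occurs $m$ times, replace its occurrences by $m$ new orthonormal letters of the same weight and sum over the $m!$ placements. This is injective, leaves the marks in place, and multiplies both forms by $m!$.

For two words $w,w'$, we now have $\lla w,w'\rra=\prod t_{gh}$, where the product is over the pairs of letters $\{g,h\}$ ordered differently in $w$ and $w'$. Here $t_{gh}=q^{|g||h|-k^2}$ if both letters are marks, and $t_{gh}=q^{|g||h|}$ otherwise. Thus $t_{gh}=1$ for two marks of weight $k$, and $|t_{gh}|<1$ in every other case. Choose unit vectors $v_{gh}^+,v_{gh}^-\in\R^2$ with inner product $t_{gh}$. Then $\lla\cdot,\cdot\rra$ is the Gram form of the vectors
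\[
v(w)=\bigotimes_{\{g,h\}}v_{gh}^{\pm},
\]
where the sign records the order of $g$ and $h$ in $w$. This proves (i) and (ii).

For (iii), let $\si'$ be obtained from $\si$ by exchanging two neighboring colors, and let $g,h$ be the marks of these colors. Every other pair of marks has the same order in all words of $\cF[\si]$ and $\cF[\si']$. Moreover, $v^+$ and $v^-$ are linearly independent when $|t|<1$. So the distinct vectors among the $v(w)$, for these words, are linearly independent. Two different words have the same vector only if $t_{gh}=1$ and they differ solely in the order of $g$ and $h$, which forces $g$ and $h$ to be adjacent. Since $\zeta_\si\sim\zeta_{\si'}$, the marks $g,h$ are adjacent and of weight $k$ in every word that occurs in $\zeta_\si$. This holds for all neighboring colors, so $\zeta_\si\in\cG[\si]$.
\end{proof}

The second lemma says that a long block of marks almost decouples the letters on its left from those on its right. We regard $\mathfrak H=\C^d\otimes\cF$ as the space of columns with entries in $L^2(M)$.

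\begin{lemma}\label{l:block}
There are numbers $\epsilon_n\to0$ with the following property. For $\si=(2,\dots,n+1)$, there are a Hilbert space $\mathfrak K$ and a unitary $U:\Mat_d(\cG[\si])\to\mathfrak H\otimes\mathfrak K$ such that
\[
\|(\Psi\otimes1)U\zeta\|\ge(1-\epsilon_n)\|y\zeta\|_2
\]
whenever $y\in\Mat_d(\Gamma_q(H\oplus\R e_f^1))$, $\zeta\in\Mat_d(\cG[\si])$ and $y\zeta\in\Mat_d(\cG[1,\dots,n+1])$. Here $\Psi x=E(y\,x\,Z_f^1)$ for $x\in\mathfrak H$.
\end{lemma}

\begin{proof}
For a graded subspace $H'\subset\widetilde H$, let $\cV(H')\subset\cF(\widetilde H)$ be the common kernel of the $\ell(h)^*$, $h\in H'$. Concatenation
\begin{equation}\label{vacuum}
\cF(H')\otimes\cV(H')\to\cF(\widetilde H)
\end{equation}
is isometric by (\ref{ccr}), and onto by induction on the weight. Under this identification, $\ell(h)$ becomes $\ell(h)\otimes1$ for $h\in H'$. So $\Gamma_q(H')$ acts on the left through the first factor.

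We may assume that $e=e_f^1$ has weight $k$, since otherwise $y\zeta=0$. Put $\cG=\cG[\si]$, and let $\cG'$ be the part of $\cG[1,\dots,n+1]$ whose first mark is $e$. These spaces are graded and reduce $\ell(h)$ for $h\in H$. Hence (\ref{vacuum}) identifies them with $\cF\otimes\cV$ and $\cF\otimes\cV'$, where $\cV=\cG\cap\cV(H)$ and $\cV'=\cG'\cap\cV(H)$. This defines $U$, with $\mathfrak K=\cV\otimes\C^d$.

Let $\cR\subset\cG$ be the closed span of the words that begin with the marks. It is an orthogonal sum of copies of $\cF$. For $\al\in\cF_a$, the operator $\ell(\al)^*$ acts on each copy as $q^{kna}\ell(\al)^*$. Therefore, for $\rho\in\cR$,
\[
\|\rho-P_\cV\rho\|^2=\sum_{a\ge1}\sum_{\al\in\cB_a}\|P_\cV\ell(\al)^*\rho\|^2\le\delta_n^2\|\rho\|^2,\qquad\delta_n^2=C_q\sum_{a\ge1}|q|^{2na}.
\]
The same estimate holds for $e\cdot\cR$ and $\cV'$. Take $n$ so large that $\delta_n<1$; for the other $n$, set $\epsilon_n=1$. Since $\ell(e)$ is isometric on $\cG$, the vector $v'=P_{\cV'}(e\cdot\rho)$ satisfies
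\[
\|v'-e\cdot P_\cV\rho\|\le2\delta_n\|\rho\|\le\epsilon_n\|v'\|,\qquad\epsilon_n=\frac{2\delta_n}{1-\delta_n}.
\]
Such vectors are dense in $\cV'$, because words beginning with a letter of $H$ are orthogonal to $\cV'$. Both $\cV'$ and $e\cdot\cV$ lie in $\cV(H)$. Tensoring with $\cF$, we see that every unit vector of $\cG'$ is within $\epsilon_n$ of $\cF\otimes(e\cdot\cV)$.

Finally, use (\ref{vacuum}) with $H'=H\oplus\R e$, noting that $\cV\subset\cV(H')$. The last subspace becomes $(\cF\cdot e)\otimes\cV$, and $y$ acts on the first factor. For $x\in\mathfrak H$, the projection of $yx$ onto $\mathfrak H\cdot e$ is $(\Psi x)\cdot e$. Thus the projection of $y\zeta\in\Mat_d(\cG')$ onto matrices over that subspace has norm $\|(\Psi\otimes1)U\zeta\|$, and the lemma follows.
\end{proof}

\section{Rigidity theorem and applications}\label{s:3}

\subsection{The general statement}

From now on, $K$ is a separable infinite-dimensional real Hilbert space, placed in weight one, with orthonormal basis $(\varepsilon_i)$.

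\begin{theorem}\label{t:main}
Let $q,r\in(-1,1)$ with $r\ne0$, let $H$ be a graded space, and put $M=\Gamma_q(H)$. Let $\pi:\Gamma_r(K)\to\Mat_d(M)$ be a nonzero normal $*$-homomorphism, not necessarily unital. Then $r=q^{k^2}$ for some $k\ge1$. Moreover, there are an integer $m\le d$, a $d\times m$ matrix $v$ over $M$ with $v^*v=1$, and linear isometries $V_1,\dots,V_m:K\to H_k$ such that
\[
\pi(X(\kappa))=v\,\diag\big(X(V_1\kappa),\dots,X(V_m\kappa)\big)\,v^*,\qquad\kappa\in K.
\]
\end{theorem}

We first derive the results of the introduction. Their uniqueness statements rest on a simple observation.

\begin{lemma}\label{l:unique}
Let $V,V':K\to H_k$ be isometries, and let $b\in M$ satisfy $X(V\kappa)b=bX(V'\kappa)$ for all $\kappa$. Then $b$ is a scalar, and $b=0$ unless $V=V'$.
\end{lemma}

\begin{proof}
The sequences $z=(V\varepsilon_i)$ and $z'=(V'\varepsilon_i)$ are unit vectors of $\widehat H_k$ orthogonal to $H$, and $X(z)b=bX(z')$. Multiply on the left by $X(z)$ and use (\ref{sandwich}). This gives $b=\langle z,z'\rangle T_{q^k}b$, so $b$ has weight zero. The last assertion is then clear.
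\end{proof}

{\it Proof of Theorem \ref{t:process}}. The process $Y$ defines an embedding of $M_r$ into $M_q$. Apply Theorem \ref{t:main} with $d=1$ and $H=H_1=L^2(\R_+)$. Necessarily $k=m=1$, and $u=v$ is a unitary. Uniqueness follows from Lemma \ref{l:unique}. If $Y$ is adapted, we can also apply Theorem \ref{t:main} with $K=H=L^2([0,t])$. By Lemma \ref{l:unique}, the resulting unitary is a scalar multiple of $u$. Hence $u\in\bigcap_{t>0}\Gamma_q(L^2([0,t]))=\C$.\qed

\medskip

{\it Proof of Theorem \ref{t:embed}}. Apply Theorem \ref{t:main} with $H=H_1=L^2(\R_+)$. We get $k=1$ and $t=\tau(vv^*)=m$. We may then take $d=m$, in which case $v$ is a unitary. By Lemma \ref{l:unique}, the embeddings $\Gamma(V)$ are irreducible and pairwise disjoint, which gives uniqueness. Assertion (i) follows because $\Gamma(V)$ is onto exactly when $V$ is. If $M_q^t\cong M_q$, then both $t$ and $1/t$ are integers, which proves (ii). For a subfactor $Q$ of finite index $t$, the basic construction gives an $M_q$-bimodule $L^2(\langle M_q,e_Q\rangle)$ of right dimension $t$. This is an embedding of $M_q$ into $M_q^t$, and (iii) follows.\qed

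\medskip

{\it Proof of Theorem \ref{t:limit}}. The limit law of $Y_t^n$ has compact support. Truncating $Y_t^n$ outside a neighborhood of this support changes it by a sequence that tends to zero in every $L^p$, $p<\infty$. So the truncated sequences define an $r$-Brownian motion $Y$ in $M_q^\omega$. By (\ref{tight}) and Proposition \ref{p:limit}, it lies in $\Gamma_q(\widehat H)$. Theorem \ref{t:main} gives $r=q^{k^2}$ and a unitary $u\in M_q^\omega$ with $u^*Y_tu\in(\cF_k)^\omega$ for all $t$.

The integer $k$ does not depend on $\omega$, and $u$ lifts to a sequence of unitaries. For every finite set $J$ of times, the quantity
\[
\inf_{w\text{ unitary}}\ \max_{t\in J}\|(1-P_k)(w^*Y_t^nw)\|_2
\]
therefore tends to zero along every free ultrafilter, hence as $n\to\infty$. A diagonal argument gives unitaries $u_n$ that work for all rational $t$. They work for all $t$, since $\|Y_t^n-Y_s^n\|_2^2\to|t-s|$.\qed

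\subsection{Proof of Theorem \ref{t:main}}

The range of $\pi$ involves only countably many letters, so we may assume that $H$ is separable. Put $p=\pi(1)$ and $Y_i=\pi(X(\varepsilon_i))$. Since $\Gamma_r(K)$ is a factor, $\tau\circ\pi$ is $\tau(p)$ times its trace. We write $E$ for the conditional expectation from $M^\omega$ onto $M$, which is the weak limit along $\omega$, and we apply it entrywise. The $Y_i$ are orthogonal, so $y=(Y_i)\in\Mat_d(M^\omega)$ satisfies $E(y)=0$.

\step{1}{The element $y$ belongs to $\Mat_d(\widehat M)$.}
For $i>N$, the elements
\[
Y_jY_iY_j-rY_i=\pi\big(W(\varepsilon_j\cdot\varepsilon_i\cdot\varepsilon_j)\big),\qquad j\le N,
\]
are orthogonal and of equal norm. Hence $\|\frac1N\sum_{j\le N}Y_jyY_j-ry\|_2=O(N^{-1/2})$. The expectation onto $\widehat M$ is $M$-bimodular, so the same estimate holds for $y'=y-E_{\widehat M}(y)$. On the other hand, Lemma \ref{l:ao} gives $\|\frac1N\sum_{j\le N}Y_jy'Y_j\|_2\le4C_r^3N^{-1/2}\|y'\|_2$. Since $r\ne0$, we conclude that $y'=0$.

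\step{2}{A central limit argument.}
Call a homogeneous vector $z\in\widehat\cF\ominus\cF$ \emph{primary} if $\ell(h)^*z=\tl(h)^*z=0$ for all $h\in H$. (We borrow this notion from \cite{LS}.) The space $\widehat\cF\ominus\cF$ reduces these operators. By induction on the weight, it is the closed span of the vectors $\al\cdot z\cdot\beta$, where $z$ is primary and $\al,\beta$ are words in a fixed countable basis of letters of $H$. The involution preserves primary vectors. So there is a countable orthonormal family of self-adjoint primary vectors $z_f=(z_{f,i})_i$, $f\in F$, such that $y$ is an $L^2$-limit of finite sums
\begin{equation}\label{approx}
\sum c_{\al,f,\beta}\otimes(\al\cdot z_f\cdot\beta),\qquad c_{\al,f,\beta}\in\Mat_d(\C).
\end{equation}
We take the representatives $z_{f,i}$ self-adjoint, bounded in $\cF$, and of the same weight as $z_f$.

Enumerate the entries of $y$ and the sequences $\al\cdot z_f\cdot\beta$. They all tend weakly to zero along $\omega$. Enumerate also the sequences of matrices $A_i=\Delta_{a,b}z_{f,i}$, where $a,b\ge1$ and $a+b$ is the weight of $z_f$. Since $z_f$ is primary, $A_i$ and $A_i^*$ tend strongly to zero along $\omega$. Their products with a fixed compact operator thus tend to zero in norm.

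For each $n$ we can therefore choose, one after another, $n^2$ distinct indices larger than $n$ such that any two of them, $i$ and $i'$, satisfy
\[
\big|\langle\xi_i,\xi'_{i'}\rangle-\delta_{i,i'}\langle\xi,\xi'\rangle\big|\le n^{-2},\qquad
\|A_i^*A_{i'}\|_\infty+\|A_iA_{i'}^*\|_\infty\le n^{-2}\quad\text{if }i\ne i'.
\]
Here $\xi,\xi'$ run over the first $n$ members of the first list, and $A$ over the first $n$ members of the second. Split these indices into sets $J_{n,1},\dots,J_{n,n}$ of size $n$. For $j\ge1$, put
\[
S_j\xi=\Big(n^{-1/2}\sum_{i\in J_{n,j}}\xi_i\Big)_{n\geq j} .
\]
Then $\langle S_j\xi,S_{j'}\xi'\rangle=\delta_{j,j'}\langle\xi,\xi'\rangle$ on the span of the first list. The Cotlar--Stein lemma shows that $\|\sum_{i\in J_{n,j}}A_i\|_\infty$ is bounded in $n$. So the vectors $e_f^j=S_jz_f$ satisfy (\ref{contr}), and they are orthonormal letters of $\widehat H$. We also require, when choosing the indices, that $|\langle\xi_i,h\rangle|\le n^{-2}$ for the same $\xi$ and the first $n$ basis letters $h$. Then the $e_f^j$ are orthogonal to $H$, and we use them as the marks of Section \ref{ss:color}.

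Set $\eta_j=S_jy$. We have two descriptions of this element. First, $\eta_j=(\pi(X(\kappa_n^j)))_n$, where the vectors $\kappa_n^j=n^{-1/2}\sum_{i\in J_{n,j}}\varepsilon_i$ are orthonormal in $j$ and tend weakly to zero. Hence $\eta_j$ is bounded, $\eta_j=\eta_j^*=p\eta_j$, and the products $\zeta_\si=\eta_{\si_1}\cdots\eta_{\si_n}$ satisfy
\begin{equation}\label{gram}
\langle\zeta_\si,\zeta_{\si'}\rangle=\tau(p)\,r^{D(\si,\si')},\qquad\si,\si'\in\mathfrak S_n.
\end{equation}
Formula (\ref{sandwich}) for $\Gamma_r(K)$ and the normality of $\pi$ also give
\begin{equation}\label{markov}
E\big(\eta_j\,\pi(x)\,\eta_j\big)=\pi(T_rx)\quad\text{for }x\in\Gamma_r(K),\qquad\text{in particular }E(\eta_j^2)=p.
\end{equation}

Second, $\eta_j$ is the limit of the sums (\ref{approx}) with $z_f$ replaced by $e_f^j$. So $\eta_j\in\Mat_d(\cF[j])$, and $\eta_j$ is obtained from $\eta_1$ by changing the color. Write $\eta_j=\sum_f\eta_{j,f}$ according to the mark that occurs. The term $\eta_{j,f}$ is the conditional expectation of $\eta_j$ onto $\Gamma_q(H\oplus\R e_f^j)$, so it is bounded and self-adjoint. Remove from $F$ every $f$ with $\eta_{1,f}=0$, and let $k$ be the least weight of the remaining marks. By (\ref{product}), $\zeta_\si\in\Mat_d(\cF[\si])$.

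\step{3}{We have $r=q^{k^2}$.}
If $q=0$, then $\cF[1,2]\perp\cF[2,1]$, and (\ref{gram}) gives $r=0$. So $q\ne0$. Put $\theta=r/q^{k^2}$, and extend $\lla\cdot,\cdot\rra$ to matrices by summing over the entries. Then
\begin{equation}\label{theta}
\lla\zeta_\si,\zeta_{\si'}\rra=\tau(p)\,\theta^{D(\si,\si')}.
\end{equation}
Lemma \ref{l:pos}(i) with $n=2$ shows that $|\theta|\le1$.

For $f\in F$, define an operator on $\mathfrak H$ by
\[
\Psi_fx=E(\eta_1xZ_f^1)=E(\eta_{1,f}\,xZ_f^1).
\]
It is a compression of the product of two commuting self-adjoint operators, so it is self-adjoint. Let $x,x'$ be columns of polynomials. Taking conditional expectations one color at a time, we find
\begin{equation}\label{transfer}
\big\langle\zeta_\si,\ x'Z_{f_1}^{\si_1}\cdots Z_{f_n}^{\si_n}x^*\big\rangle=\langle\Psi_{f_1}\cdots\Psi_{f_n}x,x'\rangle .
\end{equation}
The case $n=1$ shows that $\Psi_f\ne0$, because $\eta_{1,f}\ne0$.

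Choose $f$ of weight $k$, and a column of polynomials $x$ with $\|x\|_2=1$ and $c=\|\Psi_fx\|_2>0$. Put $t_\si=xZ_f^{\si_1}\cdots Z_f^{\si_n}x^*$. The norms $\|t_\si\|_2$ are bounded independently of $n$. The expansion of $t_\si$ into words has consecutive marks, and its coefficients do not depend on $\si$. So $t_\si\sim t_{\rm id}$ by Lemma \ref{l:pos}(ii). For even $n$, (\ref{transfer}) and Jensen's inequality give
\[
\Big\langle\!\!\Big\langle\sum_\si\zeta_\si,\ t_{\rm id}\Big\rangle\!\!\Big\rangle=\sum_\si\langle\zeta_\si,t_\si\rangle=n!\,\langle\Psi_f^nx,x\rangle\ge n!\,c^n.
\]
By the Cauchy--Schwarz inequality for $\lla\cdot,\cdot\rra$ and by (\ref{theta}), there is a constant $C$ such that
\[
n!\,c^{2n}\le C\sum_{\si\in\mathfrak S_n}\theta^{{\rm inv}(\si)}=C\prod_{i=1}^n(1+\theta+\dots+\theta^{i-1}).
\]
If $\theta<1$, the product is at most $(2/(1-\theta))^n$, which is impossible for large $n$. Hence $\theta=1$.

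By (\ref{theta}), we now have $\zeta_\si\sim\zeta_{\si'}$ for all $\si,\si'$. This has two consequences:
\begin{equation}\label{two}
\eta_1\cdots\eta_n\in\Mat_d(\cG[1,\dots,n])\quad(n\ge2),\qquad\Psi_f\Psi_g=\Psi_g\Psi_f\quad(f,g\in F).
\end{equation}
The first is Lemma \ref{l:pos}(iii). It implies that all marks have weight $k$, since the part $\eta_{1,f}\eta_2$ of $\eta_1\eta_2$ has norm $\|\eta_{1,f}\|_2\ne0$ by (\ref{markov}). The second then follows from (\ref{transfer}), because $\eta_1\eta_2\sim\eta_2\eta_1$ and $x'Z_f^1Z_g^2x^*\sim x'Z_g^2Z_f^1x^*$.

\step{4}{Diagonalization of $\eta_j$.}
Put $s=q^k$. For real $\lambda\in\ell^2(F)$, write $Z^j(\lambda)=X(\sum_f\lambda_fe_f^j)$ and $\Psi_\lambda=\sum_f\lambda_f\Psi_f$. We claim that there are a unit vector $\lambda$ and a column $v_1$ over $M$ such that
\begin{equation}\label{eigen}
v_1^*v_1=1,\qquad\eta_1v_1=v_1Z^1(\lambda).
\end{equation}

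For $x\in\mathfrak H$, we have $\|\eta_1x\|_2=\|px\|_2$, and the vectors $(\Psi_fx)Z_f^1$ are the projections of $\eta_1x$ onto mutually orthogonal subspaces. So $\sum_f\Psi_f^2\le1$ and $\|\Psi_\lambda\|\le\|\lambda\|$.

Apply Lemma \ref{l:block} to $\eta_{1,f}$ and $\zeta=\eta_2\cdots\eta_{n+1}$, as (\ref{two}) allows. Since $E(\zeta\zeta^*)=p$, we have $\|\zeta\|_2^2=\tau(p)$ and $\|\eta_{1,f}\zeta\|_2=\|\eta_{1,f}\|_2$. The vector $U\zeta/\|\zeta\|_2$ defines a state on $B(\mathfrak H)$. Any weak$^*$ limit point $\phi$ of these states, as $n\to\infty$, satisfies
\[
\sum_f\phi(\Psi_f^2)\ge\sum_f\frac{\|\eta_{1,f}\|_2^2}{\tau(p)}=1.
\]
The $\Psi_f$ commute, so $\phi$ defines a probability measure on their joint spectrum. Every point $\lambda$ of this spectrum has $\sum\lambda_f^2\le1$, so some point has $\sum\lambda_f^2=1$. For this $\lambda$, the number $1$ lies in the spectrum of $\Psi_\lambda$. Writing $Z=Z^1(\lambda)$, we also have
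\begin{equation}\label{energy}
\|\eta_1x-xZ\|_2^2\le2-2\langle\Psi_\lambda x,x\rangle\qquad\text{if }\|x\|_2=1.
\end{equation}

Let us show that $1$ is an eigenvalue. If not, there is an orthonormal sequence $x_n\in\mathfrak H$ with $\|\eta_1x_n-x_nZ\|_2\to0$. The elements $b_{mn}=x_m^*x_n\in L^1(M)$ satisfy
\[
\|b_{mn}Z-Zb_{mn}\|_1\le\|x_nZ-\eta_1x_n\|_2+\|\eta_1x_m-x_mZ\|_2\to0\qquad(m,n\to\infty).
\]
Multiplying by $Z$ and applying (\ref{sandwich}), we get $\|b_{mn}-T_sb_{mn}\|_1\to0$. By (\ref{haag}) and duality, there is an $l$ such that $T_s^l-\vp(\cdot)1$ has norm at most $1/2$ on $L^1(M)$. As $T_s$ is a contraction of $L^1(M)$, it follows that
\begin{equation}\label{gap}
\|b-\vp(b)\|_1\le2l\,\|b-T_sb\|_1,\qquad b\in L^1(M).
\end{equation}
So the $d\times(d+1)$ matrices $w_n=(x_n,\dots,x_{n+d})$ satisfy $\|w_n^*w_n-1\|_1\to0$. This is impossible, because the support of $w_n^*w_n$ has trace at most $d$, whence $\|w_n^*w_n-1\|_1\ge1$.

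Let $v_1$ be a unit eigenvector. By (\ref{energy}), $\eta_1v_1=v_1Z$. Then $v_1^*v_1$ commutes with $Z$, so $v_1^*v_1=1$ by (\ref{sandwich}) and (\ref{gap}). This proves (\ref{eigen}).

We have $pv_1=v_1$, and the projection $p_1=v_1v_1^*$ has trace one. It commutes with every $\eta_j$, because $\eta_jp_1=v_1Z^j(\lambda)v_1^*$ is self-adjoint. Hence it commutes with every $\Psi_f$. The proof of the claim used only (\ref{two}), the relations $\eta_j=\eta_j^*=p\eta_j\in\Mat_d(\cF[j])$ and $E(\eta_j^2)=p\neq0$, and the invariance under changes of color. These properties pass to $(p-p_1)\eta_j$ and $p-p_1$, unless $p=p_1$. So we may repeat the argument. The trace drops by one each time, so we stop after $m=\tau(p)\leq d$ steps, with a matrix $v=(v_1,\dots,v_m)$ such that $v^*v=1$ and $vv^*=p$.

Replace $\pi$ by $v^*\pi(\cdot)v$. Now $\pi$ is a unital map into $\Mat_m(M)$, and
\begin{equation}\label{diagonal}
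\eta_j=\diag\big(Z^j(\lambda^1),\dots,Z^j(\lambda^m)\big)
\end{equation}
for some real unit vectors $\lambda^1,\dots,\lambda^m$.

\step{5}{Identification of $\pi$.}
Let $x$ belong to the $n$th chaos of $\Gamma_r(K)$. By (\ref{markov}), (\ref{diagonal}) and (\ref{sandwich}),
\begin{equation}\label{entries}
\langle\lambda^a,\lambda^b\rangle\,T_s\big(\pi(x)_{ab}\big)=r^n\,\pi(x)_{ab},\qquad r=s^k.
\end{equation}
Since $0<|s|<1$, the entry $\pi(x)_{ab}$ has weight $nk$ if $\lambda^a=\lambda^b$, and it vanishes if $\lambda^a=-\lambda^b$.

Let us show that it also vanishes in the remaining cases. Take a unit vector $\kappa\in K$ and put $Y=\pi(X(\kappa))$. The element $Y\eta_1\eta_2Y-r^2\eta_1\eta_2$ is represented by the sequence $\pi(W(\kappa\cdot\kappa_n^1\cdot\kappa_n^2\cdot\kappa))$. Its diagonal entries therefore have weight $4k$, and they are orthogonal to $Z_f^1Z_f^2$, which has weight $2k$. By (\ref{sandwich}), this reads
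\[
\sum_b(\lambda_f^b)^2\,\|T_sY_{ab}\|_2^2=r^2(\lambda_f^a)^2.
\]
Summing over $f$ gives $\sum_b\|T_sY_{ab}\|_2^2=r^2$. On the other hand, $(Y^2-1)_{aa}$ has weight $2k$, so $\sum_b\|Y_{ab}\|_2^2=1$. With (\ref{entries}), this gives $\sum_b\langle\lambda^a,\lambda^b\rangle^2\|T_sY_{ab}\|_2^2=r^2$. Comparing the two sums, we see that $Y_{ab}=0$ unless $\lambda^a=\pm\lambda^b$, and hence unless $\lambda^a=\lambda^b$. The range of $\pi$ is generated by such elements $Y$, so it has the same block structure. We conclude that
\begin{equation}\label{graded}
\pi\text{ maps the $n$th chaos into }\Mat_m(\cF_{nk}),\qquad n\ge0.
\end{equation}

Next we show that the entries of $Y$ are linear combinations of single letters. Let $1\le c<k$. By (\ref{wick}), the component of weight $2(k-c)$ of $(Y^2)_{aa}=\sum_bY_{ab}Y_{ab}^*$ is
\[
\mu\Big(\sum_b\sum_{\al\in\cB_c}\xi_{b,\al}\otimes\xi_{b,\al}^*\Big),\qquad\xi_{b,\al}=\tl(\al)^*Y_{ab}.
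\]
It is zero by (\ref{graded}). The map $\mu$ is injective, and its argument is a sum of positive rank-one matrices. Hence every $\xi_{b,\al}$ vanishes. This means that $Y_{ab}$ is orthogonal to all words with at least two letters, so it lies in the complexification of $H_k$.

Fix an orthonormal basis $(h_i)$ of $H_k$. We can now write
\[
\pi(X(\kappa))=\sum_ic_i(\kappa)\otimes X(h_i),
\]
with Hermitian matrices $c_i(\kappa)\in\Mat_m(\C)$ that depend linearly on $\kappa$. Applying (\ref{graded}) to $X(\kappa)X(\kappa')-\langle\kappa,\kappa'\rangle$, we obtain
\begin{equation}\label{iso}
\sum_ic_i(\kappa)c_i(\kappa')=\langle\kappa,\kappa'\rangle\,1.
\end{equation}
Take unit vectors $\kappa,\kappa'$, and compute the trace of $\pi(X(\kappa)X(\kappa'))^2$ in $\Gamma_r(K)$ and in $\Mat_m(M)$. By (\ref{iso}), the two non-crossing pairings contribute the same amount on both sides. The crossing pairing gives
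\[
r\,m=q^{k^2}\sum_{i,j}{\rm Tr}\big(c_i(\kappa)c_j(\kappa')c_i(\kappa)c_j(\kappa')\big).
\]
Since $r=q^{k^2}\ne0$, the last sum equals $m$. With (\ref{iso}), we get
\[
\sum_{i,j}\big\|[c_i(\kappa),c_j(\kappa')]\big\|_2^2=2m-2m=0.
\]
So all the matrices $c_i(\kappa)$ commute, and a single scalar unitary matrix diagonalizes them. We absorb this matrix into $v$ and put $V_a\kappa=\sum_ic_i(\kappa)_{aa}h_i$. By (\ref{iso}), each $V_a:K\to H_k$ is an isometry, and $\pi$ has the form stated in Theorem \ref{t:main}.\qed

\end{document}
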